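\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{mod}}

\begin{document}

\title[Non-ergodic rational maps]{Non-Ergodic Rational Maps with Empty Fatou Set:\\ Intermingled Basins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The limit set of a finitely generated Kleinian group either has area zero or
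is the whole sphere, and in the second case the group acts ergodically. Both
statements have natural counterparts for rational maps. The first counterpart
was refuted by Buff and Ch\'eritat \cite{BC}. The second appears in Lyubich's
contribution to the problem list \cite{BL}: {\it if the Julia set of a
rational map of degree $d$ is the whole sphere, is the map ergodic with respect
to area? Does it at least have no more than $2d-2$ ergodic components?}
Ergodicity is known for postcritically finite maps with empty Fatou set, and
for a set of maps of positive measure \cite{Rees}. It fails for $e^z$
\cite{Lexp}.

In this paper we answer the first question in the negative in every degree
$d\ge2$. For each $k\le 2d-2$ we construct a map with empty Fatou set and
exactly $k$ ergodic components, so the bound proposed in the second question
cannot be lowered. The components are basins of Cantor attractors, and each of
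them has positive area in every open set. In complex dimension two we show that
an endomorphism with empty Fatou set need not have any ergodic component
or any physical measure.

The method has a parallel in the work of Epstein and Yampolsky on intertwining
\cite{EY}. They proved that the two renormalizations of a cubic polynomial can
be prescribed independently, and that the points which never reach the two
small Julia sets form a null set, provided the fixed points are repelling. We
carry out both steps for the $2d-2$ critical points of a rational map, and
prescribe the Julia set of positive area found by Avila and Lyubich
\cite{AL2}.

Products of Mandelbrot sets in spaces of rational maps were obtained by
Gauthier \cite{G}, following McMullen \cite{McM3}. We know of no published
non-ergodic rational map with empty Fatou set, but bare non-ergodicity is a
short step from \cite{BC} and \cite{G} and may have occurred to others. Here
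the ergodic decomposition is determined completely. We do not prove the upper
bound $2d-2$ for general rational maps.

\section{Preliminaries}\label{prelim}

This section collects the published results which we use, and one distortion
lemma. The results of the paper are stated in \S\ref{outline}.

\subsection{Rational maps}
{\bf Invariant sets, postcritical set, Poincar\'e functions}

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J(f)$. The
{\it postcritical set} $P(f)$ is the closure of the union of the forward orbits
of the critical values. A measurable set $X$ is {\it invariant} if
$f^{-1}(X)=X$. It is an {\it ergodic component} if it has positive area and
each of its invariant subsets is null or has null complement in $X$. Images and
preimages of null sets under $f$ are null. A probability measure is
{\it physical} if it is the limit of the averages
$\frac1n\sum_{j<n}\delta_{f^j(x)}$ for a set of $x$ of positive area (or
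volume, in higher dimension).

The following facts can be found in \cite{Mil}.
\begin{itemize}
\item[(R1)] If an open set $W$ meets $J(f)$, then $f^n(W)\supset J(f)$ for all
large $n$.
\item[(R2)] Every Fatou component is eventually mapped to an attracting basin,
a parabolic basin, or a rotation domain. The basin of an attracting or
parabolic cycle contains a critical point. Boundaries of rotation domains and
Cremer cycles lie in $P(f)$.
\item[(R3)] A repelling point $p$ of period $r$ and multiplier $\rho$ has a
{\it Poincar\'e function} $L:\C\to\hC$, with
$$L(0)=p,\qquad L'(0)\ne0,\qquad f^r(L(w))=L(\rho w).$$
It may be chosen to depend holomorphically on $f$. Its image contains $J(f)$,
and its critical values lie in $P(f)$.
\end{itemize}

\subsection{Quadratic-like maps}
{\bf Hybrid equivalence, straightening in families}

We write $Q_c(z)=z^2+c$, and $\M$ for the Mandelbrot set. A
{\it quadratic-like map} is a proper holomorphic map $g:U\to V$ of degree two
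between topological discs $U\Subset V$. Its filled Julia set $K(g)$ consists
of the points whose orbits stay in $U$. A {\it hybrid equivalence} is a
quasiconformal conjugacy between neighborhoods of filled Julia sets whose
$\bar\partial$-derivative vanishes almost everywhere on the filled Julia set.
Such a map and its inverse preserve null sets and repelling cycles.

\begin{thm}[Douady and Hubbard {\cite[Chapters I and II]{DH}}]\label{straight}
Let $g_s:U_s\to V$ be an analytic family of quadratic-like maps parametrized by
a polydisc $S$. There is a continuous function $\chi:S\to\C$ such that $g_s$ is
hybrid equivalent to $Q_{\chi(s)}$. The set $K(g_s)$ is connected if and only
if $\chi(s)\in\M$, and in that case $\chi(s)$ is determined by $g_s$.
\end{thm}

We also use the fact that $\M$ is connected.

\subsection{Quadratic polynomials}
{\bf Adding machines, a Feigenbaum map of positive area}

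Let $p_n\to\infty$ be positive integers, each dividing the next. The
{\it adding machine} is the map $a\mapsto a+1$ of the compact group
$G=\varprojlim\Z/p_n\Z$. It is minimal, it is an isometry of a suitable metric,
and all its orbits are equidistributed with respect to Haar measure. The
integers embed in $G$.

\begin{thm}[Avila and Lyubich \cite{AL2}]\label{feig}
There is a parameter $c_*\in\M$ such that $Q=Q_{c_*}$ is infinitely
renormalizable, with bounded combinatorics and a priori bounds, and
$\area J(Q)>0$.
\end{thm}

All cycles of $Q$ are repelling and its filled Julia set has empty interior.
The bounds are used in the following standard form; see \cite{McM2} and
\cite[\S2]{AL1}. There are a constant $C$ and quadratic-like maps
$Q^{p_n}:U^n\to V^n$, with connected Julia sets
$K^1\supset K^2\supset\cdots\ni0$, such that:
\begin{itemize}
\item[(F1)] $\Mod(V^n\setminus K^n)\ge 1/C$;
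\item[(F2)] $\diam V^n\to0$ and $\diam V^n\le C\diam K^{n+1}$;
\item[(F3)] $P(Q)$ may be identified with $G$ so that $Q$ is the adding machine,
the critical point is $0\in G$, and
$$P(Q)\cap V^n=P(Q)\cap K^n=p_nG.$$
\end{itemize}

\begin{thm}[Lyubich \cite{L83}; see {\cite[Theorem 3.9]{McM1}}]\label{attract}
If $J(f)\neq\hC$, then $\dist(f^n(x),P(f))\to0$ for almost every $x\in J(f)$.
\end{thm}

\subsection{Postcritically finite maps}
{\bf Transversality, the bifurcation measure}

Throughout the paper $\nu=2d-2$. Let $\cZ_d$ be the set of rational maps $f_0$
of degree $d$, other than flexible Latt\`es maps, with the following
properties. There are $\nu$ distinct critical points
$\omega_1,\ldots,\omega_\nu$, none of them lies in $P(f_0)$, and some iterate
$f_0^{\ell_i}(\omega_i)$ of each is a repelling periodic point $\beta_i$. Such
maps have empty Fatou set. The points $\omega_i$ and $\beta_i$ continue
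holomorphically to nearby maps.

The {\it bifurcation measure} is a nonzero measure on the moduli space of
rational maps of degree $d$, introduced in \cite{BB}. We need only the
following description of its support.

\begin{thm}[Buff and Epstein \cite{BE}]\label{trans}
The support of the bifurcation measure is the closure of the set of conjugacy
classes of maps in $\cZ_d$. For $f_0\in\cZ_d$ the map
$$f\mapsto\big(f^{\ell_i}(\omega_i(f))-\beta_i(f)\big)_{i=1}^{\nu},$$
written in local coordinates at the points $\beta_i$, is a submersion at $f_0$.
\end{thm}

\subsection{Tools}

The next lemma is a form of the usual combination of the Lebesgue Density
Theorem with the Koebe Distortion Theorem. We write $\D_r=\{|z|<r\}$.

\begin{lem}\label{magnify}
Let $x\in J(f)$ be a density point of a measurable set $X$, and let $0<r<1$.
Let $\varphi_n,\psi_n:\D\to\hC$ be univalent maps with
$$f^{k_n}\circ\psi_n=\varphi_n,\qquad k_n\to\infty,\qquad x\in\psi_n(\D_r).$$
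Suppose that none of the discs $\varphi_n(\D)$ contains $J(f)$, and that all of
them avoid a set $E$ with $f(E)\subset E$ and at least three points. Then
$$\area\big(\D_r\setminus\varphi_n^{-1}(f^{k_n}(X))\big)\longrightarrow0 .$$
\end{lem}

\begin{proof}
The maps $\psi_n$ omit $E$, so they form a normal family. Suppose that some
limit is nonconstant. Then a fixed neighborhood $W$ of $x$ lies in $\psi_n(\D)$
for infinitely many $n$, and $f^{k_n}(W)\subset\varphi_n(\D)$ contradicts (R1).
Hence $\psi_n\to x$ locally uniformly, and
$\delta_n=\diam\psi_n(\D_r)\to0$.

Since $x$ is a density point, $\area(\psi_n(\D_r)\setminus X)=o(\delta_n^2)$.
By the Koebe Theorem the Jacobian of $\psi_n$ on $\D_r$ is comparable to
$\delta_n^2$. Thus $\area(\D_r\setminus\psi_n^{-1}(X))\to0$. Finally,
$\psi_n^{-1}(X)\subset\varphi_n^{-1}(f^{k_n}(X))$.
\end{proof}

\section{Outline of the Results}\label{outline}

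Our principal result describes the orbit of almost every point of the sphere.

\begin{thm}[Main Theorem]\label{main}
Let $d\ge2$ and $1\le k\le 2d-2$. There is a rational map $f$ of degree $d$,
with $J(f)=\hC$ and all cycles repelling, and there are disjoint invariant sets
$B_1,\ldots,B_k$ whose union has full area, such that:
\begin{enumerate}
\item Each $B_i$ is an ergodic component, and meets every nonempty open set in
a set of positive area.
\item There are disjoint Cantor sets $A_1,\ldots,A_k$ on each of which $f$ is
conjugate to an adding machine. For almost every $x\in B_i$ there is a unique
point $\Theta(x)\in A_i$ with
$$\dist\big(f^n(x),f^n(\Theta(x))\big)\longrightarrow0 .$$
\item Every fiber of $\Theta$ has area zero.
\end{enumerate}
The closure of the set of conjugacy classes of such maps contains the support
of the bifurcation measure.
\end{thm}

In particular $f$ is not ergodic when $k\ge2$, and it has exactly $k$ physical
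measures, namely the Haar measures on the sets $A_i$. Their basins are
{\it intermingled} in the sense of \cite{AYYK}. Even for $k=1$, where $f$ is
ergodic, almost no orbit is dense.

The maps are obtained by prescribing a renormalization at every critical point.
Let $\mathbf c=(c_1,\ldots,c_\nu)\in\M^\nu$. We say that $f$ is {\it totally
renormalizable of type $\mathbf c$} if it has distinct critical points
$\omega_1,\ldots,\omega_\nu$ and quadratic-like restrictions
$f^{N_i}:U_i\to V_i$ such that:
\begin{itemize}
\item the $i$-th restriction is hybrid equivalent to $Q_{c_i}$, and its filled
Julia set $K_i$ contains $\omega_i$;
\item the sets $f^j(K_i)$, for $1\le i\le\nu$ and $0\le j<N_i$, are pairwise
disjoint.
\end{itemize}
For such a map we put
$$\cO_i=\bigcup_{j=0}^{N_i-1}f^j(K_i),\qquad \cO=\bigcup_{i=1}^\nu\cO_i,
\qquad B_i=\bigcup_{n\ge0}f^{-n}(K_i).$$
The sets $B_i$ are invariant and disjoint, and $P(f)\subset\cO$.

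\begin{thm}\label{onto}
For every $\mathbf c\in\M^\nu$, every map in $\cZ_d$ is a limit of totally
renormalizable maps of type $\mathbf c$.
\end{thm}

\begin{thm}\label{residual}
Let $f$ be totally renormalizable of type $\mathbf c$, and suppose that the
filled Julia set of each $Q_{c_i}$ has empty interior. Then $J(f)=\hC$, and
$B_i$ has positive area if and only if $J(Q_{c_i})$ does. If this happens for
at least one $i$, then $B_1\cup\cdots\cup B_\nu$ has full area.
\end{thm}

These two theorems apply equally to the Cremer polynomials of positive area
constructed in \cite{BC}. They then yield maps with empty Fatou set for which
the sphere splits, up to a null set, into $2d-2$ invariant sets of positive
area, each containing a Cremer cycle.

Part (3) of the Main Theorem has a consequence in dimension two, where
no finite ergodic decomposition need exist.

\begin{thm}\label{dimtwo}
For every $d\ge2$ there is a holomorphic endomorphism $F$ of $\PP^2$, of
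algebraic degree $d$ and with empty Fatou set, such that the averages
$\frac1n\sum_{j<n}\delta_{F^j(z)}$ converge for almost every $z$, but $F$ has
no physical measure and no ergodic component of positive volume.
\end{thm}

In dimension one the number of ergodic components is known to be bounded by the
number of critical points for a large class of non-renormalizable box
mappings \cite{CDKS}. Whether this holds for all rational maps is the part of
Lyubich's problem which we leave open.

The paper is organized as follows. Theorem \ref{onto} is proved in
\S\ref{construction}, and Theorem \ref{residual} in \S\ref{measure}. In
\S\ref{phase} we study typical orbits in a single small Julia set and complete
the proof of the Main Theorem. Theorem \ref{dimtwo} is proved in Appendix
\ref{plane}.

\section{Total renormalization}\label{construction}

\subsection{History}
An analogue of our construction is the cubic polynomial obtained by intertwining
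$Q_{c_*}$ with itself. By the Main Theorem of \cite{EY} it contains two
invariant copies of $J(Q_{c_*})$, which meet at a fixed point. By
\cite[Theorem 6.1]{EY} their preimages cover its Julia set up to a null set. So
this Julia set is essentially the union of two disjoint invariant sets of
positive area.

Intertwining is performed in sectors of the basin of infinity, and a map with
empty Fatou set offers no such room. We keep the conclusion of the surgery,
that simultaneous renormalization is onto a product of Mandelbrot sets, and
obtain it by rescaling near a postcritically finite map. This rescaling is due
to Douady and Hubbard \cite{DH} and McMullen \cite{McM3} for one critical point
and to Gauthier \cite{G} for several. We give a complete proof, since we need
to prescribe all the hybrid classes and to keep the cycles disjoint.

\subsection{Construction of the return maps}
Fix $f_0\in\cZ_d$. Let $r_i$ be the period of $\beta_i$, and for $f$ near $f_0$
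let $\rho_i$ be the multiplier and $L_i$ the Poincar\'e function of
$\beta_i(f)$. By Theorem \ref{trans} there is a holomorphic family $f_\lambda$,
with $\lambda=(\lambda_1,\ldots,\lambda_\nu)$ near $0\in\C^\nu$, such that
$$f_\lambda^{\ell_i}(\omega_i(\lambda))=L_{i,\lambda}(\lambda_i),
\qquad i=1,\ldots,\nu .$$

By (R3) we may choose $w_i$ with $L_{i,0}(w_i)=\omega_i(0)$. Since
$\omega_i(0)\notin P(f_0)$, the point $w_i$ is not critical for $L_{i,0}$. It
therefore continues to a holomorphic solution of
$L_{i,\lambda}(w_i(\lambda))=\omega_i(\lambda)$, and
$$Z_{i,\lambda}(z)=L_{i,\lambda}(w_i(\lambda)+z)$$
is a local coordinate centered at $\omega_i(\lambda)$. For small $\lambda$ and
$z$ we have
$$f_\lambda^{\ell_i}\circ Z_{i,\lambda}(z)=L_{i,\lambda}(H_i(\lambda,z)),
\qquad H_i(\lambda,z)=\lambda_i+a_i(\lambda)z^2+O(z^3).$$
Here $a_i(0)\ne0$, because $\omega_i(0)$ is a simple critical point whose orbit
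meets no other critical point. Fix a closed polydisc $\Lambda$ about $0$ and a
number $\kappa>1$ such that, on a neighborhood of $\Lambda$, all these
functions are holomorphic, $a_i\neq0$, and $|\rho_i|\ge\kappa$.

For a large integer $m$ set
$$N_i=\ell_i+mr_i,\qquad \sigma_i=a_i\rho_i^m,\qquad
Y_{i,\lambda}(\zeta)=Z_{i,\lambda}(\zeta/\sigma_i).$$
For large $m$ the map $Y_{i,\lambda}$ is univalent on $\D_{25}$. The functional
equation in (R3) gives
$f_\lambda^{N_i}\circ Y_{i,\lambda}=Y_{i,\lambda}\circ g_{i,\lambda}$, where
\begin{equation}\label{return}
g_{i,\lambda}(\zeta)=\sigma_i\big(\rho_i^mH_i(\lambda,\zeta/\sigma_i)-w_i\big)
=t_i+\zeta^2+e_i(\lambda,\zeta),\qquad t_i=\sigma_i(\rho_i^m\lambda_i-w_i).
\end{equation}
The error satisfies $e_i(\lambda,\zeta)=O(\kappa^{-m}|\zeta|^3)$, uniformly for
$\lambda\in\Lambda$ and $|\zeta|\le7$.

The numbers $t_i$ may be used as parameters.

\begin{lem}\label{param}
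For large $m$ there is a holomorphic map $t\mapsto\lambda(t)$, defined for
$\max|t_i|<4$, such that the constant terms in \eqref{return} at $\lambda(t)$
are $t_1,\ldots,t_\nu$. Moreover $\lambda(t)=O(\kappa^{-m})$.
\end{lem}

\begin{proof}
We must solve the system
$$\lambda_i=\frac{w_i(\lambda)}{\rho_i(\lambda)^m}
+\frac{t_i}{a_i(\lambda)\rho_i(\lambda)^{2m}},\qquad i=1,\ldots,\nu .$$
The right side is $O(\kappa^{-m})$ on a fixed neighborhood of $\Lambda$. By the
Cauchy estimates it is a contraction of $\Lambda$ into itself for large $m$.
Its fixed point is a uniform limit of iterates, and so is holomorphic in $t$.
\end{proof}

\subsection{Surjectivity}
All hybrid classes occur simultaneously.

\begin{prop}\label{surj}
For large $m$ and every $\mathbf c\in\M^\nu$ there is a $t$ such that, for each
$i$, the map $g_{i,\lambda(t)}$ has a quadratic-like restriction with range
$\D_{25}$ which is hybrid equivalent to $Q_{c_i}$.
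\end{prop}

\begin{proof}
Introduce one more parameter $s$, with $|s|<2$, and put
$$g_{i,t,s}(\zeta)=t_i+\zeta^2+s\,e_i(\lambda(t),\zeta).$$
For large $m$ we have $|se_i|<1/10$ and $|s\,\partial_\zeta e_i|\le|\zeta|$ on
$\overline{\D}_6$. Thus $0$ is the only critical point there, and its image is
$t_i$. By Rouch\'e's Theorem every point of $\D_{25}$ has two preimages in
$\D_6$, and these satisfy $|\zeta|^2<29.1$, so that $|\zeta|<5.4$. We obtain
analytic families of quadratic-like maps with range $\D_{25}$ and domains in
$\D_{5.4}$. Let $\chi_i(t,s)$ be the functions given by Theorem \ref{straight}.

Let $T=\{\max|t_i|\le3\}$, and for $0\le s\le1$ define $X_s:T\to\C^\nu$ by
$$X_s(t)=(\chi_1(t,s),\ldots,\chi_\nu(t,s)).$$
If $|t_i|=3$ then $|g_{i,t,s}(t_i)|\ge 5.9$, so the critical point escapes and
$\chi_i(t,s)\notin\M$. Hence $X_s(\partial T)$ is disjoint from the connected
set $\M^\nu$. It follows that the Brouwer degree of $X_s$ over $\mathbf c$ is
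independent of $s\in[0,1]$ and of $\mathbf c\in\M^\nu$.

For $s=0$ we have $\chi_i=t_i$ when $t_i\in\M$, and $\chi_i\notin\M$ otherwise.
So $X_0^{-1}(0)=\{0\}$, and $X_0$ is the identity near $0$. The degree is
therefore $1$, and the equation $X_1(t)=\mathbf c$ has a solution.
\end{proof}

\subsection{Disjointness}
{\bf Proof of Theorem \ref{onto}:}\\
For each large $m$ choose $t$ by Proposition \ref{surj}. Put
$\lambda=\lambda(t)$ and $f=f_\lambda$, and let $K_i$ be the image under
$Y_{i,\lambda}$ of the filled Julia set of the $i$-th quadratic-like map. As
$m\to\infty$ we have $f\to f_0$, and $K_i$ shrinks to the point $\omega_i(0)$.
It remains to show that the sets $f^j(K_i)$, $0\le j<N_i$, are pairwise
disjoint.

Consider the set
$$E_i=\{f_0^n(\omega_i(0)):n\ge1\}\ \cup\
\big\{f_0^j\big(L_{i,0}(w_i(0)\rho_i(0)^{-k})\big):k\ge1,\ 0\le j<r_i\big\}.$$
It is compact, since it accumulates only on the cycle of $\beta_i$. The first
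part lies in $P(f_0)$, and every point of the second part is mapped to
$\omega_i(0)$ by a positive iterate of $f_0$. As no critical point lies in
$P(f_0)$, the set $E_i$ contains no critical point.

Let $x\in K_i$ and $0<n<N_i$. If $n<\ell_i$, then $f^n(x)$ is close to
$f_0^n(\omega_i(0))$. Otherwise $n=\ell_i+(m-k)r_i+j$ with $1\le k\le m$ and
$0\le j<r_i$. Writing $f^{N_i}(x)=Z_{i,\lambda}(z')$ with
$z'=O(\kappa^{-m})$, we have
$$f^n(x)=f^j\Big(L_{i,\lambda}\big((w_i(\lambda)+z')\rho_i(\lambda)^{-k}\big)\Big).$$
Now $\rho_i(\lambda)^{-k}\to\rho_i(0)^{-k}$ uniformly in $k$ as $\lambda\to0$.
So in both cases $\dist(f^n(x),E_i)\to0$ as $m\to\infty$, uniformly in $x$ and
$n$. Consequently, for large $m$,
\begin{equation}\label{avoid}
f^n(K_i)\cap K_{i'}=\emptyset\quad\text{for all $i,i'$ and }0<n<N_i ,
\end{equation}
and the sets $K_i$ are themselves disjoint.

Suppose that $f^j(K_i)$ meets $f^{j'}(K_{i'})$. Applying $f^{N_{i'}-j'}$, we
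find that $f^n(K_i)$ meets $K_{i'}$, where $0\le n<N_i$ and
$n\equiv j+N_{i'}-j'$ modulo $N_i$. By \eqref{avoid} this forces $n=0$ and
$i=i'$, and then $j=j'$. \qed

\section{Measure of the Residual Set}\label{measure}

Here we prove Theorem \ref{residual}. Let $f$ be as in its statement. The
{\it residual set} is the complement of $B_1\cup\cdots\cup B_\nu$. We first
observe that an orbit cannot remain near $\cO$ without entering it.

\begin{lem}\label{trap}
There is $\eta>0$ such that every point $x$ with $\dist(f^n(x),\cO)<\eta$ for
all large $n$ belongs to one of the sets $B_i$.
\end{lem}

\begin{proof}
The pieces $f^j(K_i)$ of $\cO$ are disjoint compact sets permuted by $f$.
Choose $\eta_0$ so that their $\eta_0$-neighborhoods are disjoint and that of
$K_i$ lies in $U_i$. Choose $\eta<\eta_0$ so that $f$ maps the
$\eta$-neighborhood of each piece into the $\eta_0$-neighborhood of its image.
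An orbit which stays $\eta$-close to $\cO$ then follows a single cycle of
pieces. Hence for some $i$ and $n$ all the points $f^{n+jN_i}(x)$, $j\ge0$, lie
in $U_i$. This means that $f^n(x)\in K_i$.
\end{proof}

\begin{prop}\label{sphere}
The Julia set of $f$ is the whole sphere.
\end{prop}

\begin{proof}
Each $K_i$ has empty interior, so repelling cycles are dense in it and
$K_i\subset J(f)$. Thus every critical point lies in $J(f)$, and by (R2) there
is no attracting or parabolic basin.

The boundaries of a cycle of rotation domains would lie in $P(f)\subset\cO$.
The invariant curves close to these boundaries would fill an open set of points
whose orbits stay $\eta$-close to $\cO$. By Lemma \ref{trap} this open subset
of the Fatou set would lie in $\bigcup B_i\subset J(f)$, which is absurd.
\end{proof}

The set $B_i$ contains $K_i$ and is a countable union of preimages of $K_i$. So
it has positive area exactly when $K_i$ does, and hence exactly when
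$J(Q_{c_i})$ does. The following completes the proof of Theorem
\ref{residual}. Its argument is the one by which Lyubich proved Theorem
\ref{attract}.

\begin{prop}
If some $B_i$ has positive area, then the residual set has area zero.
\end{prop}

\begin{proof}
Suppose that the residual set $X$ has positive area, and let $x\in X$ be a
density point. By Lemma \ref{trap} there are times $k_n\to\infty$ such that
$f^{k_n}(x)$ converges to a point $y\notin\cO$. Let $\varphi:\D\to\hC$
parametrize a round disc disjoint from $\cO$, with $\varphi(0)=y$. Since
$P(f)\subset\cO$, for large $n$ there is a univalent map $\psi_n$ with
$f^{k_n}\circ\psi_n=\varphi$ and $x\in\psi_n(\D_{1/2})$.

Apply Lemma \ref{magnify} with $\varphi_n=\varphi$ and $E=\cO$. As $X$ is
invariant, it has full area in $\varphi(\D_{1/2})$. By (R1) and Proposition
\ref{sphere}, an iterate of $f$ maps this disc onto the sphere. So $X$ has full
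area in $\hC$, although it is disjoint from $B_i$.
\end{proof}

\section{Ergodicity and Asymptotic Phase}\label{phase}

\subsection{Typical orbits of the Feigenbaum map}
Let $Q=Q_{c_*}$ and $J=J(Q)$, and identify $P(Q)$ with $G$ by (F3).

\begin{lem}\label{shadow}
For almost every $x\in J$ there is a unique $\theta(x)\in G$ such that
$$\dist\big(Q^j(x),Q^j(\theta(x))\big)\to0\quad\text{as }j\to\infty.$$
The orbit of such a point enters every $K^n$, and $\theta(Q(x))=\theta(x)+1$.
\end{lem}

\begin{proof}
By Theorem \ref{attract} we may assume that $\dist(Q^j(x),P(Q))\to0$. The
cosets of $p_nG$ are disjoint compact sets, cyclically permuted by $Q$. As in
Lemma \ref{trap}, there is a unique residue $\theta_n\in\Z/p_n\Z$ such that the
distance from $Q^j(x)$ to the coset $\theta_n+j$ tends to zero. These residues
are compatible and define $\theta(x)\in G$. The diameters of the cosets tend to
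zero with $1/n$, which gives the stated convergence. Uniqueness holds because
the adding machine is an isometry.

For all large $j\equiv-\theta_n$ modulo $p_n$ the point $Q^j(x)$ lies in $U^n$,
and therefore in $K^n$.
\end{proof}

The function $\theta$ is measurable, and we call it the {\it phase}. Let
$k_n(x)$ be the first time at which the orbit of $x$ enters $K^n$. The sequence
$k_n(x)$ is nondecreasing. Since $\bigcap K^n=\{0\}$, it tends to infinity
unless $x$ is one of the countably many preimages of $0$.

Let $\varphi_n:\D\to V^n$ be a conformal isomorphism with $\varphi_n(0)=0$. By
(F1) there is $r<1$ such that $K^n\subset\varphi_n(\D_r)$ for all $n$.

\begin{lem}\label{fill}
Let $X\subset J$ be measurable. For almost every $x\in X$,
$$\area\big(\D_r\setminus\varphi_n^{-1}(Q^{k_n(x)}(X))\big)\longrightarrow0 .$$
\end{lem}

\begin{proof}
Put $k=k_n(x)$. For $1\le j\le k$ let $W_j$ be the component of $Q^{-j}(V^n)$
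containing $Q^{k-j}(x)$. We claim that none of these discs contains $0$.

Otherwise take the least $j$ with $0\in W_j$. Then $Q^j:W_j\to V^n$ has degree
two. Since $Q^j(0)\in V^n$, property (F3) shows that $p_n$ divides $j$. Hence
$Q^j(K^n)=K^n$, and $K^n\subset W_j$ because $K^n$ is connected and contains
$0$. Every point of $K^n$ has at least two $Q^j$-preimages in $K^n$, counted
with multiplicity. It follows that $W_j\cap Q^{-j}(K^n)=K^n$. Thus
$Q^{k-j}(x)\in K^n$, contrary to the definition of $k$.

So there is a univalent map $\psi_n$ with $Q^{k}\circ\psi_n=\varphi_n$ and
$x\in\psi_n(\D_r)$. By (F2) the discs $V^n$ shrink to $0$. We may therefore
apply Lemma \ref{magnify}, for large $n$, at a density point of $X$ with
$k_n(x)\to\infty$, taking for $E$ a forward invariant neighborhood of infinity.
\end{proof}

The first assertion below goes back to Prado's work on conformal measures
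\cite{Pr}; see also \cite{AL1}.

\begin{prop}\label{ergodic}
The set $J$ is an ergodic component of $Q$, and every fiber of $\theta$ has
area zero.
\end{prop}

\begin{proof}
Suppose that $X$ and $J\setminus X$ are invariant sets of positive area. By
Lemma \ref{fill}, for large $n$ the preimage of each of them under $\varphi_n$
occupies more than half of $\D_r$. This is impossible.

For the second assertion put $\delta_n=\diam V^n$. The Koebe Theorem gives
$$C_1^{-1}\diam K^n\le|\varphi_n'(0)|\le4\delta_n$$
with $C_1$ depending only on $r$. By (F2) we have
$$\delta_n\le C\diam K^{n+1}\le C\diam K^n,\qquad
\delta_{n+1}\le C\diam K^{n+2}\le C\delta_n .$$
So both $|\varphi_n'(0)|$ and $|\varphi_{n+1}'(0)|$ are comparable to
$\delta_n$. In particular $\varphi_n(\D_r)$ and $\varphi_{n+1}(\D_r)$ contain a
common round disc $\Delta_n$ about $0$, of radius comparable to $\delta_n$.

Suppose now that $X=\theta^{-1}(a)$ has positive area. Choose $x\in X$ as in
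Lemma \ref{fill}, with $k_n=k_n(x)\to\infty$. The phase equals $a+k_n$ on
$Q^{k_n}(X)$. By the lemma and the Koebe Theorem, each of the sets
$\theta^{-1}(a+k_n)$ and $\theta^{-1}(a+k_{n+1})$ covers $\Delta_n$ up to a set
of area $o(\delta_n^2)$. Hence for large $n$ they intersect, and so
$k_n=k_{n+1}$. This contradicts $k_n\to\infty$.
\end{proof}

\subsection{Conclusions}
{\bf Proof of Theorem \ref{main}:}\\
Let $c_i=c_*$ for $i\le k$, and $c_i=-2$ for $i>k$. By Theorems \ref{trans} and
\ref{onto}, totally renormalizable maps of type $\mathbf c$ exist, and the
closure of the set of their classes contains the support of the bifurcation
measure. Let $f$ be such a map. Since $J(Q_{-2})=[-2,2]$ has area zero, Theorem
\ref{residual} shows that $J(f)=\hC$, that $B_1,\ldots,B_k$ have positive area,
and that their union has full area.

A non-repelling cycle of $f$ would be a Cremer cycle. By (R2) it would meet
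some $K_i$, and so give a non-repelling cycle of $Q_{c_i}$. Hence all cycles
are repelling.

Fix $i\le k$, and let $h:K_i\to J$ be the restriction of a hybrid equivalence.
If $X\subset B_i$ is invariant under $f$, then $h(X\cap K_i)$ is invariant under
$Q$. By Proposition \ref{ergodic}, either $X\cap K_i$ or $K_i\setminus X$ is
null. Since $X$ and $B_i\setminus X$ are the unions of the preimages of these
two sets, one of them is null. Next, every nonempty open set $W$ is mapped onto
the sphere by some iterate $f^n$. Then $f^n(W\cap B_i)=B_i$, so $W\cap B_i$ has
positive area. This proves (1).

Put
$$A_i=\bigcup_{j=0}^{N_i-1}f^j\big(h^{-1}(P(Q))\big).$$
The $N_i$ sets in this union are disjoint and cyclically permuted, and the
return map to the first is conjugate to the adding machine on $G$. So $A_i$ is
a Cantor set on which $f$ is conjugate to the adding machine on
$\varprojlim\Z/N_ip_n\Z$. For almost every $x\in B_i$ there is an $n$ such that
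$f^n(x)\in K_i$ and the phase of $h(f^n(x))$ is defined. Set
$$\Theta(x)=(f|_{A_i})^{-n}\Big(h^{-1}\big(\theta(h(f^n(x)))\big)\Big).$$
By Lemma \ref{shadow} and the uniform continuity of $f$, the orbits of $x$ and
$\Theta(x)$ are asymptotic. No other point of $A_i$ has this property, since
the adding machine is an isometry. This proves (2).

Finally, a fiber of $\Theta$ is contained in a countable union of sets
$f^{-n}(h^{-1}(\theta^{-1}(a_n)))$ with $a_n\in G$. These are null by
Proposition \ref{ergodic}, which proves (3). \qed

\appendix

\section{Absence of physical measures in dimension two}\label{plane}

Here we prove Theorem \ref{dimtwo}. Let $f$ be given by the Main Theorem with
$k=1$. Identify the attractor $A_1$ with a compact group on which $f$ acts by
adding $1$, so that $\Theta(f(x))=\Theta(x)+1$.

We use the symmetric product construction of Ueda \cite{U}. The quotient of
$\hC\times\hC$ by the exchange of factors is $\PP^2$, and the projection $\pi$
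is a branched double cover. The map $f\times f$ descends to a holomorphic
endomorphism $F$ of algebraic degree $d$. If $x\ne y$ are periodic points of
$f$, then $\pi$ is locally biholomorphic at $(x,y)$, and $\pi(x,y)$ is a
repelling periodic point of $F$. Such points are dense, so the Fatou set of $F$
is empty.

For almost every pair $(x,y)$ the difference
$$b(x,y)=\Theta(y)-\Theta(x)\in A_1$$
is defined, and it is invariant under $f\times f$. By part (3) of the Main
Theorem and Fubini's Theorem, every level set of $b$ is null. The unordered
pair $\{b,-b\}$ descends to an $F$-invariant measurable function on $\PP^2$,
with values in a compact metric space and with null level sets. An invariant
function is almost everywhere constant on an ergodic component. Hence $F$ has
no ergodic component of positive volume.

The orbit of $(x,y)$ is asymptotic to that of $(\Theta(x),\Theta(y))$. The
latter is equidistributed with respect to the image of Haar measure under
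$a\mapsto(a,a+b)$, where $b=b(x,y)$. Denote by $m_b$ the projection of this
measure to $\PP^2$. Then the averages along the orbit of $\pi(x,y)$ converge to
$m_b$. The support of $m_b$ is $\{\pi(a,a+b):a\in A_1\}$, which determines $b$
up to sign. So any given measure is the limit of the averages only on a null
set, and $F$ has no physical measure. \qed

\begin{thebibliography}{AYYK}

\bibitem[AYYK]{AYYK} J. Alexander, J. Yorke, Z. You and I. Kan, {\it Riddled
basins}, Internat. J. Bifur. Chaos {\bf 2} (1992).

\bibitem[AL1]{AL1} A. Avila and M. Lyubich, {\it Hausdorff dimension and
conformal measures of Feigenbaum Julia sets}, J. Amer. Math. Soc. {\bf 21}
(2008).

\bibitem[AL2]{AL2} A. Avila and M. Lyubich, {\it Lebesgue measure of Feigenbaum
Julia sets}, Ann. of Math. {\bf 195} (2022).

\bibitem[BB]{BB} G. Bassanelli and F. Berteloot, {\it Bifurcation currents in
holomorphic dynamics on $\PP^k$}, J. Reine Angew. Math. {\bf 608} (2007).

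\bibitem[BL]{BL} B. Bielefeld and M. Lyubich (eds.), {\it Problems in
holomorphic dynamics}, Stony Brook IMS preprint, 1992, arXiv:math/9205209.

\bibitem[BC]{BC} X. Buff and A. Ch\'eritat, {\it Quadratic Julia sets with
positive area}, Ann. of Math. {\bf 176} (2012).

\bibitem[BE]{BE} X. Buff and A. Epstein, {\it Bifurcation measure and
postcritically finite rational maps}, in Complex Dynamics: Families and
Friends, A K Peters, 2009.

\bibitem[CDKS]{CDKS} T. Clark, K. Drach, O. Kozlovski and S. van Strien,
{\it The dynamics of complex box mappings}, Arnold Math. J. {\bf 8} (2022).

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, {\it On the dynamics of
polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. {\bf 18} (1985).

\bibitem[EY]{EY} A. Epstein and M. Yampolsky, {\it Geography of the cubic
connectedness locus I: Intertwining surgery}, Stony Brook IMS preprint 1996/10,
arXiv:math/9608213.

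\bibitem[G]{G} T. Gauthier, {\it Higher bifurcation currents, neutral cycles,
and the Mandelbrot set}, Indiana Univ. Math. J. {\bf 63} (2014).

\bibitem[L1]{L83} M. Lyubich, {\it On typical behavior of the trajectories of a
rational mapping of the sphere}, Soviet Math. Dokl. {\bf 27} (1983).

\bibitem[L2]{Lexp} M. Lyubich, {\it Measurable dynamics of the exponential},
Siberian Math. J. {\bf 28} (1987).

\bibitem[McM1]{McM1} C. McMullen, {\it Complex Dynamics and Renormalization},
Ann. of Math. Studies 135, Princeton, 1994.

\bibitem[McM2]{McM2} C. McMullen, {\it Renormalization and 3-Manifolds which
Fiber over the Circle}, Ann. of Math. Studies 142, Princeton, 1996.

\bibitem[McM3]{McM3} C. McMullen, {\it The Mandelbrot set is universal}, in The
Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000.

\bibitem[Mi]{Mil} J. Milnor, {\it Dynamics in One Complex Variable}, third
edition, Ann. of Math. Studies 160, Princeton, 2006.

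\bibitem[P]{Pr} E. Prado, {\it Ergodicity of conformal measures for unimodal
polynomials}, Conform. Geom. Dyn. {\bf 2} (1998).

\bibitem[R]{Rees} M. Rees, {\it Positive measure sets of ergodic rational
maps}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986).

\bibitem[U]{U} T. Ueda, {\it Fatou sets in complex dynamics on projective
spaces}, J. Math. Soc. Japan {\bf 46} (1994).

\end{thebibliography}

\end{document}
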